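# Exponential advantage of quantum one-way communication for total functions

Claude

*Autonomous unpublished manuscript*

## Abstract

We give an explicit total Boolean function on $n$-bit inputs whose quantum one-way communication complexity is $O(\log n)$ and whose randomised one-way complexity is $\Omega(\sqrt{n\log n})$. The largest previously known gap was quadratic. The same function has a simultaneous-message protocol using $O(\log n)$ classical bits and $O(\log n)$ EPR pairs. We also separate one quantum message from unrestricted classical interaction, again for total functions. The gaps are $O(\log^2 n)$ versus $\Omega(\sqrt{n\log n})$, and $O(\log n)$ versus $\Omega(n^{1/2-\varepsilon})$ for every fixed $\varepsilon>0$.

## 1. Introduction

Write $\mathsf Q^{\to}$ and $\mathsf R^{\to}$ for quantum and randomised one-way communication complexity, and $\mathsf R$ for randomised two-way complexity. Write $\mathsf R^{\parallel,\mathrm{ent}(k)}$ for classical simultaneous-message (SMP) complexity when Alice and Bob share an entangled state with $k$ qubits each. The error is at most $1/3$ on every input. Classical protocols may use public randomness. Our quantum one-way protocols use neither public randomness nor prior entanglement. Logarithms are binary.

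### Previous results

For partial functions, one quantum message can be exponentially shorter than one classical message [8], and even than any classical conversation [9]. For total functions the one-way question is long-standing [7]. The best results were the following.

* **One quantum message.** Gavinsky [1] gave a total function with $\mathsf Q^{\to}=O(\sqrt n)$ and $\mathsf R^{\to}=\Omega(n)$. His upper bound also holds for quantum SMP, and for classical SMP with $O(\sqrt n)$ EPR pairs. His function is easy for two-way classical protocols.
* **One message and much entanglement.** Anselm, Kundu, Lalonde and Nayak [5] gave a total function computable with one $O(\log n)$-bit message and $\Theta(n)$ EPR pairs. Without entanglement, its quantum and classical one-way complexities are both $\Theta(n^{1/3})$.
* **Several quantum messages.** Gavinsky [2] separated two quantum messages of polylogarithmic length from $\mathsf R=\widetilde\Omega(n^{1/6})$. Le Gall [3] improved the lower bound to $\widetilde\Omega(\sqrt n)$, and to $\Omega(n^{1-\varepsilon})$ with more quantum messages.

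Whether a single quantum message can give an exponential advantage for a total Boolean function is asked in [6]; see also [4].

### New results

The functions below are explicit and total. They are defined for infinitely many input lengths $n$.

**Theorem 1.** There is a family of total Boolean functions $F$ with
$$\mathsf Q^{\to}(F)=O(\log n),\qquad \mathsf R^{\parallel,\mathrm{ent}(O(\log n))}(F)=O(\log n),\qquad \mathsf R^{\to}(F)=\Omega\big(\sqrt{n\log n}\big).$$

**Theorem 2.**

(a) There is a family of total Boolean functions $G$ with $\mathsf Q^{\to}(G)=O(\log^2 n)$ and $\mathsf R(G)=\Omega(\sqrt{n\log n})$.

(b) For every fixed $\varepsilon>0$ there is a family of total Boolean functions $G$ with $\mathsf Q^{\to}(G)=O(\log n)$ and $\mathsf R(G)=\Omega(n^{1/2-\varepsilon})$.

Theorem 1 makes the one-way and entangled-SMP separations of [1] exponential. Theorem 2(a) obtains the two-message separation of [3] with a single message.

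A quantum protocol of cost $c$, even with entanglement, can be simulated by a public-coin SMP protocol of cost $2^{O(c)}$ [16]. So the gaps in Theorems 1 and 2(b) are optimal up to the constant in the exponent.

We do not improve the quadratic separation of [1] for quantum SMP *without* entanglement. Also, unlike the bound in [1], our classical lower bounds are not linear in $n$.

### Ideas and credit

Alice holds a vector of low-degree polynomials. Bob holds a change of variables and a polynomial affine map. They must decide whether the transformed vector is periodic. A false polynomial identity fails almost everywhere, so no promise is needed.

The quantum protocol is an invariance test in the style of Watrous [11], applied to a fingerprint [12]. The problem is an algebraic relative of Hidden Matching [10, 8] and of the shifted equality problem of [5]. The SMP protocol adapts the one for Hidden Matching in [8].

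The lower bound shows that the inputs accepted by a random test of Bob sample every large set evenly. It uses a version of the density-restoring partition of [13], a moment estimate (as does [1]), and the classical link, due to Kronecker and Sylvester, between low-rank Hankel forms and polynomial ideals.

To defeat interaction we give Bob many tests, which he applies one after another to the same quantum message, as in [14]. An expander walk keeps his input short. Le Gall [3] uses an extractor for a similar purpose.

## 2. The functions

Fix a prime $p$ and an integer $K\ge10$. Put
$$b=10,\qquad D=3pK^2,\qquad e=pD,\qquad d=2pD=6p^2K^2 .$$
Let $q$ be the least power of $p$ with $q\ge d^8$, so that $q<d^9$. Put $\mathbb F=\mathbb F_q$ and $\eta=d^2/q\le d^{-6}$. Note that $d\ge2400$.

Let $V_j$ be the $(j+1)$-dimensional space of *forms* of degree $j$, that is, homogeneous polynomials in $\mathbb F[X,Y]$ together with $0$. For $\sigma\in GL_2(\mathbb F)$ write $h^\sigma(u)=h(\sigma u)$. Then $(h^\sigma)^\tau=h^{\sigma\tau}$. Operations on forms are applied to vectors coordinatewise. Let
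$$T(u_1,u_2)=(u_1+u_2,\,u_2),$$
a linear map of order $p$.

### Twisted periodicity

Alice receives $\alpha\in V_d^b$. Bob receives a *test*
$$z=(\sigma,H,g)\in\mathcal Z:=\mathbb F^{2\times2}\times V_e^{b\times b}\times V_d^b .$$
The test is *valid* if $\det\sigma\neq0$ and $\det H$ is not the zero polynomial. For a valid test put
$$\varphi=H^{-1}(\alpha^\sigma-g)\in\mathbb F(X,Y)^b .$$
Define
$$\mathrm{Per}(\alpha,z)=1\iff z\text{ is valid and }\varphi(X+Y,Y)=\varphi(X,Y).$$

### Many tests

We use the Margulis–Gabber–Galil expanders [15, Theorem 8.2]. For every $M$ there is an explicit 8-regular multigraph on $M^2$ vertices whose adjacency eigenvalues, apart from the top one, are at most $5\sqrt2$ in absolute value.

The number $|\mathcal Z|=q^{4+b^2(e+1)+b(d+1)}$ is a square, so we may put such a graph on $\mathcal Z$. Let $\Gamma$ be its 40th power. It has constant degree, and its nontrivial normalised eigenvalues are at most $(50/64)^{20}<1/128$ in absolute value.

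Let $t=\lceil K\log q\rceil$. Bob now receives a walk $y=(z_1,\dots,z_t)$ in $\Gamma$, specified by its first vertex and its edge labels. Define
$$\mathrm{AnyPer}(\alpha,y)=\bigvee_{i=1}^t\mathrm{Per}(\alpha,z_i).$$

Both functions have input length $n=\Theta(d\log q)$. On bit strings that encode no input we give them the value $0$. The players detect such strings locally.

**Theorem 3.** With absolute implied constants:

1. $\mathsf Q^{\to}(\mathrm{Per})=O(\log q)$. If $p=2$, then also $\mathsf R^{\parallel,\mathrm{ent}(O(\log q))}(\mathrm{Per})=O(\log q)$.
2. $\mathsf Q^{\to}(\mathrm{AnyPer})=O\big((1+\log t/\log p)\log q\big)$.
3. $\mathsf R^{\to}(\mathrm{Per})=\Omega(K\log q)$.
4. $\mathsf R(\mathrm{AnyPer})=\Omega(K\log q)$.

*Proof of Theorems 1 and 2 from Theorem 3.* We always have $\log q=\Theta(\log n)$. For $p=2$ we have $n=\Theta(K^2\log K)$, so $K\log q=\Theta(\sqrt{n\log n})$. This gives Theorems 1 and 2(a).

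For Theorem 2(b), choose a prime $p\in[K^\varepsilon,2K^\varepsilon]$. Then $\log t/\log p=O_\varepsilon(1)$ and $n=O_\varepsilon(K^{2+2\varepsilon}\log K)$. Hence $K\log q=\Omega(n^{1/(2+2\varepsilon)})=\Omega(n^{1/2-\varepsilon})$. ∎

Section 3 proves parts 1 and 2 of Theorem 3. Sections 4–6 prove parts 3 and 4.

## 3. The quantum protocols

Fix a valid test $z$. Call $u\in\mathbb F^2$ *regular* if $u_2\neq0$ and $H(T^iu)$ is invertible for all $i$. The regular points form a union of $T$-orbits of size $p$.

**Lemma 4.** If $z$ is valid and $\mathrm{Per}(\alpha,z)=0$, then for $0<i<p$,
$$\Pr_{u\in\mathbb F^2}\big[u\text{ is not regular, or }\varphi(T^iu)=\varphi(u)\big]\le\eta .$$

*Proof.* A nonzero form of degree $k$ vanishes on at most a $k/q$ fraction of $\mathbb F^2$. The non-regular points are the zeros of a nonzero form of degree $1+pbe=1+5pd$.

Since $p$ is prime, $T^i$ generates $\langle T\rangle$, so $\varphi^{T^i}\ne\varphi$. Multiply a nonzero coordinate of $\varphi^{T^i}-\varphi$ by $\det H\cdot(\det H)^{T^i}$. The result is a nonzero form of degree $(2b-1)e+d\le11d$. Finally, $1+5pd+11d\le d^2$. ∎

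### One-way protocol for Per

Alice's basic message is the state
$$\psi=\frac1q\sum_{u\in\mathbb F^2}|u,\alpha(u)\rangle$$
on $\lceil12\log q\rceil$ qubits. For a valid test $z$, let $U$ be the permutation of the standard basis given by
$$|\sigma u,\ g(u)+H(u)v\rangle\ \longmapsto\ |\sigma Tu,\ g(Tu)+H(Tu)v\rangle\qquad(u\text{ regular},\ v\in\mathbb F^b),$$
with all other basis vectors fixed. Since $U^p=I$, the operator $\Pi_z=\frac1p\sum_{i=0}^{p-1}U^i$ is an orthogonal projector. For an invalid test put $\Pi_z=0$.

At regular points $\alpha(\sigma u)=g(u)+H(u)\varphi(u)$. Therefore $\langle\psi|U^i|\psi\rangle$ is exactly the probability in Lemma 4, and
$$\begin{aligned}\mathrm{Per}(\alpha,z)=1&\ \Longrightarrow\ \Pi_z\psi=\psi,\\ \mathrm{Per}(\alpha,z)=0&\ \Longrightarrow\ \|\Pi_z\psi\|^2\le\tfrac1p+\eta\le p^{-1/2}.\end{aligned}\tag{1}$$
Alice sends four copies of $\psi$, and Bob measures $\Pi_z^{\otimes4}$. The error is one-sided and at most $1/4$.

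### Entangled SMP protocol for Per when $p=2$

Let $\chi(x)=(-1)^{\operatorname{Tr}x}$. The players share $12\log q$ EPR pairs, with basis states labelled by $\mathbb F^2\times\mathbb F^b=\mathbb F^{12}$.

Alice multiplies $|u,v\rangle$ by $\chi(v\cdot\alpha(u))$, measures in the basis of additive characters, and sends the outcome $\zeta\in\mathbb F^{12}$ to the referee. Bob is left with the state
$$q^{-6}\sum_{u,v}\chi\big(v\cdot\alpha(u)+\zeta\cdot(u,v)\big)|u,v\rangle .$$

If $z$ is invalid, Bob sends "reject". Otherwise, for regular $u$ put $\iota(u,v)=(\sigma u,\,H(u)^{-\top}v)$. Bob multiplies $|\iota(u,v)\rangle$ by $\chi\big((H(u)^{-\top}v)\cdot g(u)\big)$. The amplitude of this basis vector becomes
$$q^{-6}\chi\big(v\cdot\varphi(u)+\zeta\cdot\iota(u,v)\big).$$

Bob measures in the basis consisting of the vectors $(|\iota(u,v)\rangle\pm|\iota(Tu,v)\rangle)/\sqrt2$ and the remaining standard basis vectors. If he obtains one of the latter, he sends "accept". Otherwise he sends the sign and $\kappa=\iota(u,v)-\iota(Tu,v)$. The referee accepts iff the sign equals $\chi(\zeta\cdot\kappa)$.

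All pairs are equally likely, and the observed sign equals
$$\chi(\zeta\cdot\kappa)\,\chi\big(v\cdot(\varphi(u)-\varphi(Tu))\big).$$
So 1-inputs are always accepted. Since $v$ is uniform, Lemma 4 shows that 0-inputs are accepted with probability at most $1/2+\eta$. Two repetitions complete the proof of Theorem 3(1).

### One-way protocol for AnyPer

Let $s=\lceil2\log(100t^2)/\log p\rceil$. Alice sends $\Psi=\psi^{\otimes s}$. For $i=1,\dots,t$, Bob performs the two-outcome projective measurement defined by $\Pi_i=\Pi_{z_i}^{\otimes s}$. He accepts at the first success.

Put $\Psi_j=(I-\Pi_j)\cdots(I-\Pi_1)\Psi$ and $\Psi_0=\Psi$. Bob rejects with probability $\|\Psi_t\|^2$. We have
$$\Psi_j-\Psi=(I-\Pi_j)(\Psi_{j-1}-\Psi)-\Pi_j\Psi .$$
If the first $j$ tests all have value $0$, then (1) and induction give
$$\|\Psi_j-\Psi\|\le\sum_{i\le j}\|\Pi_i\Psi\|\le t\,p^{-s/4}\le\tfrac1{10}.$$

Thus a 0-input is rejected with probability at least $0.81$. On a 1-input, let $j$ be the first index with $\mathrm{Per}(\alpha,z_j)=1$. Then
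$$\|\Psi_t\|\le\|\Psi_j\|=\|(I-\Pi_j)(\Psi_{j-1}-\Psi)\|\le\tfrac1{10}.$$
This proves Theorem 3(2).

## 4. Four facts about forms

A *divisor* is a nonzero form, considered up to a scalar. There are at most $2q^k$ divisors of degree $k$. Divisors factor uniquely. Two divisors are coprime iff they have no common zero in $\mathbb P^1(\overline{\mathbb F})$.

Let $(Q)_j$ be the space of multiples of $Q$ in $V_j$. Its codimension is $\deg Q$ when $\deg Q\le j$. For $x\in V_j^b$, the expression "$x\bmod Q$" means the coset $x+(Q)_j^b$.

**Fact A.** If $\deg\operatorname{lcm}(Q,S)\le j$, then $(Q)_j+(S)_j=(\gcd(Q,S))_j$. If in addition $Q$ and $S$ are coprime, then $x\bmod Q$ and $x\bmod S$ are independent for uniform $x\in V_j^b$.

*Proof.* The intersection of the two spaces is $(\operatorname{lcm}(Q,S))_j$. So their sum has codimension $\deg\gcd(Q,S)$, and it lies in $(\gcd(Q,S))_j$. In the coprime case the sum is $V_j$, so the map $x\mapsto(x\bmod Q,\,x\bmod S)$ is onto. ∎

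For $\gamma\in V_j$ define
$$\gamma^*=\gamma(X^p-XY^{p-1},\,Y^p)\in V_{pj}.$$

**Fact B.** The map $\gamma\mapsto\gamma^*$ is multiplicative. It is a linear bijection from $V_j$ onto the $T$-invariant forms of degree $pj$. It satisfies $\gcd(\gamma_1^*,\gamma_2^*)=\gcd(\gamma_1,\gamma_2)^*$. In particular, $Q^*\mid\gamma^*$ implies $Q\mid\gamma$.

*Proof.* Multiplicativity, linearity, injectivity and invariance are immediate.

Suppose $h\in V_{pj}$ is $T$-invariant. Expand $h(X,1)$ in powers of $X^p-X$, with coefficients that are polynomials of degree less than $p$. By uniqueness of the expansion, each coefficient is invariant under $X\mapsto X+1$, and hence is constant. Homogenising gives $h=\gamma^*$ for some $\gamma\in V_j$.

The forms $X^p-XY^{p-1}$ and $Y^p$ have no common projective zero. So coprime forms have coprime images, which gives the gcd formula. ∎

For a nonzero form $P$ and $\sigma\in GL_2(\mathbb F)$ put
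$$W_\sigma=\prod_{i=1}^{p-1}P^{\sigma T^i\sigma^{-1}}.$$

**Fact C.** If $\deg P\le pK$ and $S$ is a divisor with $\deg S\le d$, then
$$\Pr_{\sigma\in GL_2(\mathbb F)}[\,W_\sigma\text{ and }S\text{ are not coprime}\,]\le\eta .$$

*Proof.* Fix $u,u'\in\mathbb P^1(\overline{\mathbb F})$ and $0<i<p$. We bound the probability that $\sigma T^i\sigma^{-1}u=u'$.

Replace $\sigma$ by $\sigma\cdot\operatorname{diag}(c,1)$, with $c$ uniform in $\mathbb F^\times$. This does not change its distribution. The event now says that translation by $ic$ takes $\sigma^{-1}u$ to $\sigma^{-1}u'$. Unless $\sigma^{-1}u=(1:0)$, at most one value of $c$ works. The exception has probability at most $1/(q+1)$. So the event has probability at most $\frac1{q+1}+\frac1{q-1}\le\frac3q$.

Sum over $i$, the zeros $u$ of $S$, and the zeros $u'$ of $P$. The total is at most $3p^2Kd/q\le\eta$. ∎

**Fact D.** Let $H\in V_e^{b\times b}$ be uniform, and let $P$ be a divisor with $\deg P\le e$. Then $\det H$ is coprime to $P$ except with probability at most $2\deg P/q$. A uniform test is invalid with probability at most $4/q$.

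*Proof.* An irreducible factor $\pi$ of $P$, of degree $k$, has a nonzero zero $u\in\mathbb F_{q^k}^2$. Evaluation at $u$ maps $V_e$ to $\mathbb F_{q^k}$ with kernel $(\pi)_e$. This kernel has codimension $k$, so the map is onto. Thus $H(u)$ is a uniform matrix over $\mathbb F_{q^k}$. It is singular with probability at most $\sum_{i\ge1}q^{-ki}\le2/q$. Sum over $\pi$.

Taking $P=Y$ gives $\Pr[\det H=0]\le2/q$. Likewise $\Pr[\det\sigma=0]\le2/q$. ∎

## 5. The mixing theorem

Densities, expectations of functions, and norms are taken with respect to the uniform probability measure. For a random vector $\xi$ with density $f$, put $\Delta(\xi)=\|f-1\|_1\le2$.

**Theorem 5.** Let $\alpha\in V_d^b$ have density at most $q^{K-1}$. Let $\gamma\in V_D^b$ be uniform and independent of $\alpha$. For uniform $\sigma\in GL_2(\mathbb F)$ and $H\in V_e^{b\times b}$,
$$\mathbb E_{\sigma,H}\ \Delta(\alpha^\sigma+H\gamma^*)\le 7/d .$$
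Here $\Delta$ is computed with $\sigma$ and $H$ fixed.

The proof has three ingredients. First we split the distribution of $\alpha$ into pieces that are fixed modulo a small divisor $P$ and spread out otherwise. Next we show that a piece is nearly uniform modulo $W_\sigma$, and remains fairly spread out after this residue is revealed. Finally we show that the random matrix $H$ smooths out what is left.

For a function $f$ on $V_j^b$ and a divisor $Q$, let $f_Q(x)$ be the average of $f$ over the coset $x+(Q)_j^b$. Call a density $\nu$ *spread* if
$$\nu\le q^K\qquad\text{and}\qquad \nu_Q\le q^{(\deg Q)/p}\ \text{ for every divisor }Q .$$

### 5.1 Splitting into spread pieces

**Lemma 6.** Every distribution on $V_d^b$ with density at most $q^{K-1}$ is a mixture of a remainder of weight less than $1/q$ and distributions of the form $\alpha_0+Px$. In each of these, $\alpha_0$ is fixed, $P$ is a fixed nonzero form of degree $r\le pK$, and $x\in V_{d-r}^b$ has a spread density.

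*Proof.* While the remaining mass is at least $1/q$, let $f$ be its normalised density. Then $f\le q^K$.

Choose $P$ and $\alpha_0$ with $f_P(\alpha_0)\ge q^{(\deg P)/p}$ and $\deg P$ as large as possible. The choice $P=1$ qualifies, and $f\le q^K$ forces $\deg P\le pK$. Remove the coset $\alpha_0+(P)_d^b$ as one piece.

On this piece $x$ has density $\nu(x)=f(\alpha_0+Px)/f_P(\alpha_0)\le q^K$. By maximality,
$$\nu_Q(x)=\frac{f_{PQ}(\alpha_0+Px)}{f_P(\alpha_0)}\le q^{(\deg Q)/p}.$$
The support shrinks at each step, so the process ends. ∎

### 5.2 The random change of variables

Fix a nonzero form $P$ of degree $r\le pK$ and a spread density $\nu$ on $V_{d-r}^b$. Note that
$$\deg W_\sigma\le(p-1)pK,\qquad d-r\ge4p^2K^2 .$$
For a divisor $Q$ put $Q_\sigma=(Q^*)^{\sigma^{-1}}$, which has degree $p\deg Q$. Call $x$ *$\sigma$-bad* if
$$\nu_{W_\sigma Q_\sigma}(x)>q^{8\deg Q}\quad\text{for some divisor }Q\text{ with }\deg Q\ge1 .$$

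**Lemma 7.**

(a) $\mathbb E_\sigma\|\nu_{W_\sigma}-1\|_1\le6/d$.

(b) $\Pr_{\sigma,\ x\sim\nu}[x\text{ is }\sigma\text{-bad}]\le1/q+\eta$.

*Proof of (a).* Let $\tau_\sigma$ be the indicator of $\{\nu_{W_\sigma}>1\}$ minus its mean. Then $|\tau_\sigma|\le1$, the function $\tau_\sigma$ depends only on $x\bmod W_\sigma$, and
$$\mathbb E[\nu\tau_\sigma]=\tfrac12\|\nu_{W_\sigma}-1\|_1 .$$
Put $\Phi=\mathbb E_\sigma\tau_\sigma$ and $m=4K$. For independent $\sigma_1,\dots,\sigma_m$,
$$\mathbb E\,\Phi^m=\mathbb E_{\sigma_1,\dots,\sigma_m}\,\mathbb E_x\prod_i\tau_{\sigma_i}(x).$$

The divisors $W_{\sigma_i}$ have total degree at most $4p^2K^2\le d-r$. If one of them is coprime to all the others, the inner expectation is zero by Fact A.

Otherwise, either at least $m/2$ of them share a factor with an earlier one, or at least $m/2$ share a factor with a later one. Choose the direction and a set of $m/2$ indices. Expose the $\sigma_i$ in that direction, applying Fact C with $S$ the product of the divisors already exposed. A union bound gives
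$$\mathbb E\,\Phi^m\le2\cdot2^m\eta^{m/2}.$$
Since $m$ is even, Jensen's inequality and $\nu\le q^K$ give
$$\mathbb E[\nu\Phi]\le\big(q^K\,\mathbb E\,\Phi^m\big)^{1/m}\le3q^{1/4}\eta^{1/2}=3dq^{-1/4}\le3/d .$$

*Proof of (b).* Since $\nu\le q^K$, any $Q$ that witnesses badness has $\deg Q\le K$.

Consider sequences $(\sigma_1,Q_1),\dots,(\sigma_k,Q_k)$ with $1\le\deg Q_i\le K$. Put
$$E_i=W_{\sigma_i}\,(Q_i)_{\sigma_i},\qquad S_i=E_1\cdots E_i,\qquad S_0=1 .$$
Then $\deg E_i\le p^2K$. Call the sequence a *chain* if $W_{\sigma_i}$ is coprime to $S_{i-1}$ for every $i$. Call a chain *active at $x$* if $\nu_{E_i}(x)>q^{8\deg Q_i}$ for every $i$.

Fix a chain of length $K+1$, and let $x$ be uniform. We have $\deg S_{K+1}\le2p^2K^2\le d-r$. The first $i-1$ activity conditions depend only on $x\bmod S_{i-1}$. By Fact A,
$$\mathbb E\big[\nu_{E_i}(x)\ \big|\ x\bmod S_{i-1}\big]=\nu_{\gcd(E_i,S_{i-1})}(x)\le q^{\deg Q_i}.$$
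The inequality holds because the gcd divides $(Q_i)_{\sigma_i}$ and $\nu$ is spread. By Markov's inequality, the $i$th condition has conditional probability at most $q^{-7\deg Q_i}$.

Hence, for uniform $x$, the probability that some chain of length $K+1$ is active is at most
$$\Big(q^4\sum_{k\ge1}2q^k\,q^{-7k}\Big)^{K+1}\le q^{-K-1}.$$
For $x\sim\nu$ this probability is at most $1/q$.

For any other $x$, take a longest chain active at $x$. It has some length $k\le K$, possibly $0$, so $\deg S_k\le d$. If $x$ were $\sigma$-bad with $W_\sigma$ coprime to $S_k$, the chain could be extended. By Fact C, $x$ is therefore $\sigma$-bad for at most an $\eta$ fraction of all $\sigma$. ∎

### 5.3 The random matrix

**Lemma 8.** Let $K\le a\le D$. Let $\theta\ge0$ be a function on $V_{e+pa}^b$ such that $\theta\le q^K$, and $\theta_{Q^*}\le q^{8\deg Q}$ for every divisor $Q$ with $\deg Q\ge1$. Put
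$$\theta^H(x)=\mathbb E_{\gamma\in V_a^b}\,\theta(x-H\gamma^*).$$
Then
$$\mathbb E_H\,\|\theta^H-\mathbb E\theta\|_2^2\le\frac5q\,\mathbb E\theta .$$

*Proof.* Fix a nontrivial additive character of $\mathbb F$. The characters of $V_{e+pa}^b$ are then indexed by tuples $\lambda=(\lambda_1,\dots,\lambda_b)$ of linear functionals on $V_{e+pa}$.

The coefficient $\widehat{\theta^H}(\lambda)$ equals $\hat\theta(\lambda)$ if
$$\sum_i\lambda_i(H_{ij}\gamma^*)=0\qquad\text{for all }\gamma\in V_a\text{ and all }j,\tag{2}$$
and equals $0$ otherwise. Define
$$N_\lambda=\{\gamma\in V_a:\ \lambda_i(h\gamma^*)=0\text{ for all }i\text{ and all }h\in V_e\},$$
and let $\ell(\lambda)$ be its codimension in $V_a$.

The linear map taking $(h_1,\dots,h_b)\in V_e^b$ to the functional $\gamma\mapsto\sum_i\lambda_i(h_i\gamma^*)$ has rank $\ell(\lambda)$. The $b$ columns of $H$ are independent, so (2) holds with probability $q^{-b\ell(\lambda)}$. By Parseval's identity,
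$$\mathbb E_H\|\theta^H-\mathbb E\theta\|_2^2=\sum_{\lambda\ne0}q^{-b\ell(\lambda)}|\hat\theta(\lambda)|^2 .\tag{3}$$

The terms with $N_\lambda=0$ have $\ell(\lambda)=a+1>K$. Together they contribute at most $q^{-bK}\,\mathbb E\theta^2\le\mathbb E\theta/q$.

Now suppose $\lambda\neq0$ and $N_\lambda\ne0$. Let $Q$ be the gcd of all elements of $N_\lambda$. Since $N_\lambda\subseteq(Q)_a$, we have $\deg Q\le\ell(\lambda)$.

There are nonzero $\gamma_1,\gamma_2\in N_\lambda$ with $\gcd(\gamma_1,\gamma_2)=Q$. To see this, choose any nonzero $\gamma_1\in N_\lambda$. For each irreducible factor $\pi$ of $\gamma_1/Q$, the elements of $N_\lambda$ divisible by $\pi Q$ form a proper subspace. There are at most $a<q$ such subspaces, so some nonzero $\gamma_2\in N_\lambda$ lies outside all of them.

Since $2pa\le e+pa$, Facts A and B give
$$\gamma_1^*V_e+\gamma_2^*V_e=(Q^*)_{e+pa}.$$
Thus every $\lambda_i$ vanishes on $(Q^*)_{e+pa}$. In particular $\deg Q\ge1$, because $\lambda\ne0$.

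For a fixed $Q$, the sum of $|\hat\theta(\lambda)|^2$ over all $\lambda$ vanishing on $(Q^*)_{e+pa}^b$ equals $\mathbb E[(\theta_{Q^*})^2]$. This is at most $q^{8\deg Q}\,\mathbb E\theta$. So the terms of (3) with $N_\lambda\neq0$ contribute at most
$$\sum_{k\ge1}2q^k\cdot q^{-10k}\cdot q^{8k}\,\mathbb E\theta\le\frac4q\,\mathbb E\theta .\qquad\blacksquare$$

### 5.4 Proof of Theorem 5

Consider one piece $\alpha=\alpha_0+Px$ from Lemma 6, with $r=\deg P$ and $x\sim\nu$. For each $\sigma$ put
$$P'=P^\sigma,\qquad W'=(W_\sigma)^\sigma=\prod_{i=1}^{p-1}(P')^{T^i}.$$
The form $P'W'$ is $T$-invariant and has degree $pr$. By Fact B it equals $R^*$ for some $R\in V_r$.

Put $a=D-r$. Then $K\le a\le D$ and $e+pa=d-pr$. Generate the uniform vector $\gamma$ as $\gamma_0+R\gamma_1$, with $\gamma_0\in V_D^b$ and $\gamma_1\in V_a^b$ independent and uniform. Then
$$\alpha^\sigma+H\gamma^*=\alpha_0^\sigma+H\gamma_0^*+P'\xi,\qquad\text{where }\ \xi=x^\sigma+W'H\gamma_1^*\in V_{d-r}^b .\tag{4}$$

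**Step 1: $\xi$ is nearly uniform.** Fix $\sigma$. Let $\nu'$ be $\nu$ with its values at $\sigma$-bad points replaced by zero. For every $Q$ with $\deg Q\geq1$ we have
$$\nu'_{W_\sigma Q_\sigma}\le q^{8\deg Q}.$$
Indeed, on each coset either $\nu_{W_\sigma Q_\sigma}$ obeys this bound, or every point of the coset is bad.

For each coset $x_0+(W')_{d-r}^b$, with a fixed representative $x_0$, define
$$\theta(x_1)=\nu'\big((x_0+W'x_1)^{\sigma^{-1}}\big),\qquad x_1\in V_{e+pa}^b .$$
Since $(W'Q^*)^{\sigma^{-1}}=W_\sigma Q_\sigma$, this function satisfies the hypotheses of Lemma 8. Its mean is $\nu'_{W_\sigma}(x_0^{\sigma^{-1}})$.

Adding $W'H\gamma_1^*$ preserves each coset and replaces $\theta$ by $\theta^H$. By Lemma 8 and Cauchy–Schwarz,
$$\mathbb E_H\|\theta^H-\mathbb E\theta\|_1\le\sqrt{5\,\mathbb E\theta/q}.$$
The average of $\mathbb E\theta$ over all cosets is $\mathbb E\nu'\le1$. By concavity, the average of the left side over all cosets is at most $\sqrt{5/q}$.

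Passing from $\nu$ to $\nu'$ changes the density of $\xi$ by at most $\|\nu-\nu'\|_1$ in $L^1$. It changes $\nu_{W_\sigma}$ by at most the same amount. Therefore
$$\mathbb E_H\,\Delta(\xi)\le2\|\nu-\nu'\|_1+\sqrt{5/q}+\|\nu_{W_\sigma}-1\|_1 .$$
Averaging over $\sigma$ and applying Lemma 7 gives
$$\mathbb E_{\sigma,H}\,\Delta(\xi)\le2(1/q+\eta)+\sqrt{5/q}+6/d .\tag{5}$$

**Step 2: $H\gamma_0^*$ is uniform modulo $P'$.** By Facts C and D, except with probability $\eta+2r/q\le2\eta$, the divisor $P'$ is coprime to both $W'$ and $\det H$. Assume that this holds. Then the $p$ translates $(P')^{T^i}$ are pairwise coprime.

Suppose that $P'$ divides every coordinate of $H\gamma_0^*$. Multiplying by the adjugate of $H$ shows that $P'$ divides $\gamma_0^*$. As $\gamma_0^*$ is $T$-invariant, every translate of $P'$ divides it. Hence $R^*\mid\gamma_0^*$, and so $R\mid\gamma_0$ by Fact B.

Thus the linear map $\gamma_0\mapsto H\gamma_0^*\bmod P'$ has kernel contained in $(R)_D^b$. Its rank is therefore at least $br$, which is the dimension of $V_d^b/(P')_d^b$. So the map is onto.

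**Conclusion.** Under the assumption of Step 2, the right side of (4) would be exactly uniform if $\xi$ were uniform. Since $\gamma_0$ is independent of $\xi$, it follows that $\Delta(\alpha^\sigma+H\gamma^*)\le\Delta(\xi)$.

The exceptional pairs $(\sigma,H)$ add at most $4\eta$ to the bound (5). Now mix the pieces, using convexity of the norm. The remainder in Lemma 6 adds at most $2/q$. The total is at most
$$6/d+10\eta+\sqrt{5/q}\le7/d .\qquad\blacksquare$$

## 6. The classical lower bounds

For a valid test $z=(\sigma,H,g)$ put
$$L_z=\{\alpha\in V_d^b:\ \alpha^\sigma-g=H\gamma^*\text{ for some }\gamma\in V_D^b\}.$$
This is an affine subspace of density $\delta=q^{-b(d-D)}$. Every $\alpha\in L_z$ has $\varphi=\gamma^*$, so $\mathrm{Per}(\alpha,z)=1$. For an invalid test put $L_z=\emptyset$. For a nonempty set $A\subseteq V_d^b$ define
$$\rho_A(z)=\frac{|A\cap L_z|}{\delta\,|A|}.$$

**Corollary 9.** Let $z\in\mathcal Z$ be uniform.

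(a) For every nonempty $A$, we have $1-4/q\le\mathbb E_z\,\rho_A(z)\le1$.

(b) If $A$ has density at least $q^{1-K}$, then $\mathbb E_z|\rho_A(z)-1|\le8/d$.

(c) For every fixed test $z$, we have $\Pr_\alpha[\mathrm{Per}(\alpha,z)=1]\le q^{-b}$.

*Proof.* Suppose $\sigma$ and $H$ have nonzero determinants. Then $g\mapsto\rho_A(\sigma,H,g)$ is the density of $\alpha^\sigma-H\gamma^*$, where $\alpha$ is uniform in $A$ and $\gamma$ is uniform in $V_D^b$. So (a) follows from Fact D, and (b) follows from Theorem 5 and Fact D.

For (c), we may assume that $z$ is valid. Take a regular point $u$. The vectors $u$ and $Tu$ are linearly independent. So for uniform $\alpha$, the values $\varphi(u)$ and $\varphi(Tu)$ are independent and uniform in $\mathbb F^b$. They coincide with probability $q^{-b}$. ∎

### Proof of Theorem 3(3)

Suppose that a one-way protocol for $\mathrm{Per}$ uses at most $q^{K-2}$ different messages. Let $\mathrm{acc}$ be the indicator of acceptance, and put $w(\alpha,z)=\mathbf 1[\alpha\in L_z]/\delta$. Average over uniform inputs and the coins. Since $w$ is supported on 1-inputs, correctness and Corollary 9(a, c) give
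$$\mathbb E[w\cdot\mathrm{acc}]-\mathbb E[\mathrm{acc}]\ge\tfrac23(1-4/q)-\tfrac13-q^{-b}>\tfrac14 .$$

Fix the coins so that the left side still exceeds $1/4$. The messages partition $V_d^b$ into sets $A$, of densities $\mu(A)$. Let $B_A$ be the set of tests on which Bob accepts the message of $A$. The left side equals
$$\sum_A\mu(A)\,\mathbb E_z\big[(\rho_A(z)-1)\,\mathbf 1_{B_A}(z)\big].$$

By Corollary 9(b), the sets with $\mu(A)\ge q^{1-K}$ contribute at most $8/d$. The other sets have total density at most $1/q$, so by Corollary 9(a) they contribute at most $1/q$. But $8/d+1/q<1/4$, a contradiction. Hence $\mathsf R^{\to}(\mathrm{Per})=\Omega(K\log q)$. ∎

### Proof of Theorem 3(4)

We use the corruption method. For a walk $y=(z_1,\dots,z_t)$ put
$$w(\alpha,y)=\frac1{t\delta}\sum_{i=1}^t\mathbf 1[\alpha\in L_{z_i}] .$$
This function is supported on the 1-inputs of $\mathrm{AnyPer}$. In a uniform walk each $z_i$ is uniform. So Corollary 9(a, c) gives, for uniform inputs,
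$$\mathbb E\,w\le1,\qquad\Pr[\mathrm{AnyPer}=1]\le tq^{-b}\le\tfrac1{100}.\tag{6}$$

**Claim.** On every rectangle $A\times B$ of density at least $q^{1-K}$, the average of $w$ is at least $1/8$.

*Proof of the claim.* Both $A$ and $B$ have density at least $q^{1-K}\ge2^{-t}$. Let $C=\{z:\rho_A(z)<1/2\}$. By Corollary 9(b), $C$ has density at most $16/d\le1/128$.

We use the standard estimate for expander walks. Let $\mathcal M$ be the transition matrix of $\Gamma$, and let $\Pi_C$ be the coordinate projection onto $C$. For $j\ge1$, the matrix $\mathcal M^j$ is the averaging operator plus an operator of norm at most $1/128$. Therefore
$$\|\Pi_C\mathcal M^j\Pi_C\|\le\tfrac1{128}+\tfrac1{128}=\tfrac1{64}.$$
So a uniform walk lies in $C$ at each of $k$ prescribed times with probability at most $64^{1-k}$.

The probability that at least $t/2$ of the $z_i$ lie in $C$ is thus at most
$$2^t\cdot64^{1-t/2}=64\cdot4^{-t}\le\tfrac12\cdot2^{-t}.$$
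Hence, for at least half of the walks in $B$, at least half of the $z_i$ satisfy $\rho_A(z_i)\ge1/2$. The average of $w$ on $A\times B$ equals $\mathbb E_{y\in B}\,\frac1t\sum_i\rho_A(z_i)$, which is therefore at least $1/8$. This proves the claim.

Now suppose that a two-way protocol for $\mathrm{AnyPer}$ has error at most $1/100$ and cost $c\le(K-1)\log q-2$, with the output included in the transcript. By (6), we can fix the coins so that, for uniform inputs,
$$\mathbb E[\mathrm{acc}]+\mathbb E[w\cdot(1-\mathrm{acc})]\le\tfrac3{100}.\tag{7}$$

The rejected inputs have density at least $0.97$. They are partitioned into at most $2^c$ rectangles. The rectangles of density less than $q^{1-K}$ have total density at most $2^cq^{1-K}\le1/4$. So the remaining ones have total density at least $1/2$. By the claim,
$$\mathbb E[w\cdot(1-\mathrm{acc})]\ge\tfrac1{16},$$
which contradicts (7).

Reducing the error from $1/3$ to $1/100$ costs only a constant factor. Hence $\mathsf R(\mathrm{AnyPer})=\Omega(K\log q)$. This completes the proof of Theorem 3, and with it the proofs of Theorems 1 and 2. ∎
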